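# An infinite no-three-in-line set of linear growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a set $S\subset\mathbb Z^2$ with no three points on a line such that $|S\cap[n]^2|\ge cn$ for every $n$. This disproves a conjecture of Erde and settles the extensible no-three-in-line problem up to a constant factor. The best previous bound was $\Omega(n/\sqrt{\log n})$. The result extends to every sequence of points in the plane in which $O(\sqrt n)$ of the first $n$ terms are collinear. We also prove the colouring conjecture of Payne and Wood: any $n$ points with at most $\sqrt n$ on a line can be partitioned into $O(\sqrt n)$ sets in general position.

## 1. Introduction

A set is in *general position* if no three of its points are collinear. Write $[n]=\{1,\dots,n\}$. Logarithms are natural.

### Erde's problem

A subset of $[n]^2$ in general position has at most $2n$ points, and Hall, Jackson, Sudbery and Wild [8] constructed one with $(3/2-o(1))n$ points. Their construction, like the earlier one of Erdős, works modulo a prime that depends on $n$.

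Erde [1, Problem 5] asked whether a single infinite set can have linear size in every square. He conjectured that it cannot: every $S\subset\mathbb Z^2$ in general position should satisfy
$$\liminf_{n\to\infty}|S\cap[n]^2|/n=0 .$$
The question also appears in Green's list [7, Problem 72].

Nagy, Nagy and Woodroofe [12] gave computational evidence against the conjecture and constructed a set with $\Omega(n/\log^{1+\varepsilon}n)$ points in $[n]^2$. The best previous bound is $\Omega(n/\sqrt{\log n})$, due to Ghosal [5]. Ghosal and Goenka [6] obtained linear growth when only collinear *quadruples* are forbidden.

**Theorem 1.** *There are $c>0$ and a set $S\subset\mathbb Z^2$ in general position such that $|S\cap[n]^2|\ge cn$ for all $n\ge1$.*

No arithmetic property of the grid is needed.

**Theorem 2.** *For every $K\ge1$ there is $c_K>0$ with the following property. Let $x_1,x_2,\dots$ be distinct points of $\mathbb R^2$ such that, for every $n$, at most $K\sqrt n$ of $x_1,\dots,x_n$ are collinear. Then some set $S$ in general position contains at least $c_K\sqrt n$ of $x_1,\dots,x_n$ for every $n\ge1$.*

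To deduce Theorem 1, list $\mathbb N^2$ in increasing order of the larger coordinate. The hypothesis holds with $K=2$, and the first $n^2$ points form $[n]^2$. We do not attempt to optimise the constant.

### The Payne–Wood colouring conjecture

Payne and Wood [13] made two conjectures about sets of $n$ points with at most $\sqrt n$ on a line. The first, that there is a subset of size $\Omega(\sqrt n)$ in general position, was recently proved by Pham, Quang-Ham and Xue [14].

The second is stronger: the whole set can be partitioned into $O(\sqrt n)$ subsets in general position (Conjecture 11 in the arXiv version of [13]). Payne and Wood proved the bound $O(\sqrt n\log^{3/2}n)$. Balogh, Clemen, Dumitrescu and Liu [2, Theorem 22] improved it to $O(\sqrt n\log n)$. The case $\ell=\lfloor\sqrt n\rfloor$ of our next theorem proves the conjecture.

**Theorem 3.** *Let $2\le\ell\le n$. Every set of $n$ points in $\mathbb R^2$ with at most $\ell$ on a line can be partitioned into*
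$$O\Big(\ell+\sqrt{n\log\ell/\log n}\Big)$$
*sets in general position.*

### Method and credits

We select points one at a time, using weights that are martingales. The process comes from work of Martinsson and Steiner [10] and Dhawan [4], and was extended to hypergraphs by Yu and Zhang [16]. Essentially the same process is applied to collinear triples in [14], where it gives lower bounds on selection probabilities for a finite set with equal weights. Erde's problem requires weights of infinitely many scales, and a conclusion that holds at all scales simultaneously.

Our main tool is an idea of Basu, Dhawan and Methuku [3], from their work on Ramsey numbers of loose triangles. Call a set in a graph *2-independent* if no two of its vertices are adjacent or have a common neighbour. They observe that the product of the weights over such a set is a supermartingale. The set is therefore no more likely to be selected than under independent sampling.

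In our setting the graph is generated by the process itself, so exact 2-independence is unavailable. We prove an approximate version of their inequality (Lemma 5), and show that any two points are almost 2-independent apart from the line joining them (Lemma 7). Applying the inequality to sets of logarithmic size gives high moment bounds. These replace the usual entropy argument and yield failure probabilities that are summable over all scales.

We use two external results.

* **Szemerédi–Trotter [15].** For $s\ge2$, the number of lines containing at least $s$ of $n$ given points of $\mathbb R^2$ is $O(n^2/s^3+n/s)$.
* **McDiarmid [11].** Let $f$ be a function of $M$ independent variables that changes by at most $b$ when one variable changes. Then $\mathbb P(f\ge\mathbb Ef+z)\le\exp(-2z^2/(Mb^2))$ for $z\ge0$.

## 2. A weighted selection theorem

A *linear space* is a set $V$ with a family of subsets of size at least two, called lines, such that any two points $u\ne v$ lie on exactly one line $L(uv)$. We take $V=[N]$ or $V=\mathbb N$, with the usual order.

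For a weight function $w$ and a set $A\subseteq V$, write $w(A)=\sum_{x\in A}w(x)$ and $A_{<v}=\{x\in A:x<v\}$. Put
$$\lambda_v=\log(1/w(v)),\qquad \delta=10^{-3},\qquad\varepsilon=10^{-6}.$$

**Theorem 4.** *There is an absolute constant $w_0>0$ with the following property. Let $V$ be a linear space and let $w:V\to(0,w_0]$ be non-increasing. Suppose that for every $v\in V$:*

* **(W1)** *$w(L_{<v})\le\varepsilon$ for every line $L\ni v$;*
* **(W2)** *$\sum_{L\ni v}w(L_{<v})^2\le\varepsilon\lambda_v$;*
* **(W3)** *$w(u)\le w(v)^{1/5}$ whenever $x<u<v$ are collinear.*

*Then there is a random set $I\subseteq V$ in general position such that:*

* **(a)** *$w(v)-w(v)^2\le\mathbb P(v\in I)\le w(v)$ for every $v$;*
* **(b)** *if $U$ is a finite set of points of equal weight $\rho$ and $w(U)\ge\rho^{-1/2}$, then $\operatorname{Var}|I\cap U|\le\rho^{\delta/2}w(U)^2$.*

The proof occupies Sections 2–5. Throughout it, $w_0$ is assumed sufficiently small, so every $\lambda_v$ is large.

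For $x<v$ put $s_v(x)=w(L(xv)_{<v})$. Since $s_v(x)\ge w(x)$, condition (W2) gives
$$\sum_{x<v}w(x)^2\le\sum_{x<v}w(x)s_v(x)=\sum_{L\ni v}w(L_{<v})^2\le\varepsilon\lambda_v. \tag{1}$$
In particular $(v-1)w(v)^2\le\lambda_v$. Hence, for every $h>0$,
$$v\le w(v)^{-3},\qquad w(\{x<v:s_v(x)\ge h\})\le\lambda_v/h. \tag{2}$$

### The process

Give each point the initial weight $p_0(v)=w(v)$ and the *cap* $r(v)=w(v)^{1-\delta}$. For $y=1,2,\dots$ perform the following step.

1. Put $q_y=p_{y-1}(y)$ if $p_{y-1}(y)\le r(y)$, and $q_y=0$ otherwise.
2. Select $y$ with probability $q_y$. Let $\xi_y$ be the indicator that $y$ is selected.
3. Say that $y$ *threatens* a point $v>y$ if $L(yv)$ contains a selected point $x<y$. Say that $y$ *acts on* $v$ if it threatens $v$ and $p_{y-1}(v)\le r(v)$. If $y$ acts on $v$, put
$$p_y(v)=p_{y-1}(v)\,\frac{1-\xi_y}{1-q_y}.$$
Leave all other weights unchanged.

Let $I$ be the set of selected points. Write $p(v)=p_{v-1}(v)$, and call $v$ *bad* if $p(v)>r(v)$. A weight that exceeds its cap never changes again.

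The set $I$ is in general position. Indeed, suppose $x<y<v$ are collinear and $x,y\in I$. Then $y$ threatens $v$, so after step $y$ the weight of $v$ is either zero or above its cap. In both cases $q_v=0$.

The number $q_y$, and the sets of points that $y$ threatens and acts on, are determined before step $y$. Thus $(p_t(v))_t$ is a martingale. Also $q_y\le r(y)\le1/2$, so $(1-q_y)^{-1}\le e^{2q_y}$ and $p(v)\le2r(v)\le1$. Since $\mathbb P(v\in I)=\mathbb Eq_v$ and $\mathbb Ep(v)=w(v)$, we obtain
$$w(v)-\mathbb P(v\text{ is bad})\le\mathbb P(v\in I)\le w(v). \tag{3}$$
Successive conditioning gives, for every finite set $S$,
$$\mathbb P(S\subseteq I)\le\prod_{v\in S}r(v). \tag{4}$$
Finally, let $b>0$, and let $b_x\in[0,b]$ be deterministic numbers, finitely many of them nonzero. For every $m>0$,
$$\mathbb P\Big(\sum_xb_x\xi_x>2\sum_xb_xq_x+mb\Big)\le e^{-m}. \tag{5}$$
Indeed, $e^z\le1+2z$ on $[0,1]$, so $\exp\big(\sum_{x\le t}(b_x/b)(\xi_x-2q_x)\big)$ is a supermartingale, and Markov's inequality applies.

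## 3. Products and moments

For a fixed set $A\subseteq V$, define
$$p^A(v)=w(v)\prod_{\substack{y\notin A\\ y\text{ acts on }v}}\frac{1-\xi_y}{1-q_y},\qquad J^A(u,v)=\sum_{\substack{y\notin A\\ y\text{ threatens }u\text{ and }v}}q_y .$$
Thus $p^\varnothing(v)=p(v)$. The quantity $J^A(u,v)$ measures the common neighbourhood of $u$ and $v$ outside $A$. The next lemma is our version of the product inequality of [3].

**Lemma 5.** *Let $S\subseteq V$ be finite. Suppose that either*

* *$A$ is arbitrary and $Y_v=p^A(v)$ for all $v\in S$; or*
* *$A=\varnothing$ and, for a fixed $S_0\subseteq S$, we have $Y_v=\xi_v$ on $S_0$ and $Y_v=p(v)$ on $S\setminus S_0$.*

*If $\sum_{\{u,v\}\subseteq S}J^A(u,v)\le\tau$ on an event $\mathcal E$, then*
$$\mathbb E\Big[\mathbf 1_{\mathcal E}\prod_{v\in S}Y_v\Big]\le e^{2\tau}\prod_{v\in S}w(v).$$

*Proof.* In the first case put $S_0=\varnothing$. Let $Y_v(t)$ be the expression defining $p^A(v)$ with the product restricted to $y\le t$, except that $Y_v(t)=\xi_v$ when $v\in S_0$ and $t\ge v$.

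For $y\notin A$, let $d_y$ be the number of points of $S$ on which $y$ acts. For $y\in A$ put $d_y=0$. Define
$$M_t=\exp\Big(-2\sum_{y\le t}\binom{d_y}2q_y\Big)\prod_{v\in S}Y_v(t).$$
We check that $M_t$ is a supermartingale by considering step $y$.

* If $y\notin S_0$ and $d_y=0$, nothing changes.
* If $y\notin S_0$ and $d=d_y\ge1$, then $M_{y-1}$ is multiplied by a factor of conditional mean $(1-q_y)^{1-d}e^{-d(d-1)q_y}\le1$.
* If $y\in S_0$ and $d_y=0$, the factor $p(y)$ is replaced by $\xi_y$, whose conditional mean is $q_y\le p(y)$.
* If $y\in S_0$ and $d_y\ge1$, then $M_y$ contains the factor $\xi_y(1-\xi_y)=0$.

Hence $\mathbb EM_{\max S}\le\prod_{v\in S}w(v)$. Since $\sum_y\binom{d_y}2q_y\le\sum_{\{u,v\}\subseteq S}J^A(u,v)$, the lemma follows. ∎

We mostly take $\tau=1/3$, so that $e^{2\tau}<2$. The following lemma turns product bounds into tail bounds. It is in the spirit of the moment method of Janson, Oleszkiewicz and Ruciński [9].

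**Lemma 6.** *Let $(Z_\alpha)_{\alpha\in\mathcal A}$ be finitely many nonnegative random variables. Let $\mu_\alpha\ge0$ satisfy $\sum_\alpha\mu_\alpha\le\mu$. For each $\alpha$ fix a set $\Gamma(\alpha)\subseteq\mathcal A$ containing $\alpha$. Call $\alpha,\beta$ unrelated if $\beta\notin\Gamma(\alpha)$ and $\alpha\notin\Gamma(\beta)$. Let $m$ be a positive integer, $\kappa>0$, and $\mathcal E$ an event. Suppose that:*

* **(i)** *$\mathbb E[\mathbf 1_{\mathcal E}\prod_{\alpha\in B}Z_\alpha]\le2\prod_{\alpha\in B}\mu_\alpha$ for every set $B$ of at most $m$ pairwise unrelated indices;*
* **(ii)** *on $\mathcal E$, we have $\sum_{\beta\in\Gamma(\alpha)}Z_\beta\le\kappa$ for every $\alpha$.*

*Then*
$$\mathbb P\Big(\mathcal E\text{ holds and }\sum_\alpha Z_\alpha>3(\mu+m\kappa)\Big)\le2e^{-m}.$$

*Proof.* Expand $(\sum Z_\alpha)^m$ as a sum over tuples $(\alpha_1,\dots,\alpha_m)$. For each tuple, form the digraph on $[m]$ with an arc $i\to j$ when $\alpha_j\in\Gamma(\alpha_i)$.

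Choose a minimal set $R\subseteq[m]$ from which every vertex is reachable. By minimality, no arc joins two distinct elements of $R$. So the indices $\alpha_i$, $i\in R$, are pairwise unrelated, and in particular distinct. The digraph also has a spanning forest with root set $R$ and all arcs directed away from the roots.

For a given $R$ of size $k$ there are at most $m^{m-k}$ such forests. Fix one, and sum over the non-root indices, removing one leaf at a time. By (ii), on $\mathcal E$ each of these sums contributes a factor at most $\kappa$. Then apply (i) to the roots. This gives
$$\mathbb E\Big[\mathbf 1_{\mathcal E}\Big(\sum_\alpha Z_\alpha\Big)^m\Big]\le2\sum_{k=1}^m\binom mk\mu^k(m\kappa)^{m-k}\le2(\mu+m\kappa)^m.$$
Markov's inequality completes the proof. ∎

## 4. Any two points are almost 2-independent off their line

Write $J(u,v)=J^{L(uv)}(u,v)$. For $y<u$ we have $q_y\le w(u)^{-\delta}w(y)$. Therefore
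$$J^\varnothing(u,v)\le J(u,v)+w(u)^{-\delta}s_v(u)\qquad(u<v). \tag{6}$$

**Lemma 7.** *For all $u<v$ and every positive integer $m$,*
$$\mathbb P\big(J(u,v)>m^2w(v)^{1/20}\big)\le4ve^{-m}.$$

The two deterministic estimates in the proof are weighted analogues of those in [14, Section 2.1].

*Proof.* Put $\omega=w(v)^{1/5}$, $\Lambda=w(v)^{-\delta}$ and $\lambda=\lambda_v\ge\lambda_u$. Note that $r(x)\le\Lambda w(x)$ for $x\le v$.

Let $\mathcal A$ be the set of triples $(a,b,y)$ with
$$a,b<y<u,\qquad y\notin L(uv),\qquad a\in L(yu),\qquad b\in L(yv).$$
Put $Z_{(a,b,y)}=r(y)\xi_a\xi_b$ and $\mu_{(a,b,y)}=r(y)r(a)r(b)$. Then $J(u,v)\le\sum Z_\alpha$.

In each triple, the lines $L(au)=L(yu)$ and $L(bv)=L(yv)$ are distinct and meet only at $y$. So $a\ne b$, and $(a,b)$ determines $y$. By (W3), $w(y)\le\omega$.

*The total mean.* Summing over the points $y$ that occur in some triple,
$$\sum_\alpha\mu_\alpha\le\Lambda^3\sum_yw(y)s_u(y)s_v(y).$$
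Let $h=\omega^{1/3}$. By (1), the terms with $\min(s_u(y),s_v(y))<h$ contribute at most $2h\lambda$ to the last sum. Each $y$ is determined by the pair of lines $L(yu),L(yv)$. So by (2) the remaining terms contribute at most
$$\omega\Big(\sum_{\substack{L\ni u\\ w(L_{<u})\ge h}}w(L_{<u})\Big)\Big(\sum_{\substack{L\ni v\\ w(L_{<v})\ge h}}w(L_{<v})\Big)\le\frac{\omega\lambda^2}{h^2}.$$
Thus we may take $\mu=3\Lambda^3\lambda^2\omega^{1/3}$.

*The contribution of one point.* Fix $a$, and consider the triples with first entry $a$, assuming there are some. Their contribution to $\sum Z_\alpha$ is at most $\sum r(y)\xi_b$. In this sum each $b$ occurs at most once, with coefficient at most $\Lambda\omega$.

The points $y$ that occur lie on $L(au)$, which does not contain $v$. So the lines $L(yv)$ are distinct for distinct $y$. By Cauchy–Schwarz, (W1) and (W2),
$$\sum r(y)q_b\le\Lambda^2\sum_yw(y)s_v(y)\le\Lambda^2\Big(\sum_yw(y)^2\Big)^{1/2}\Big(\sum_ys_v(y)^2\Big)^{1/2}\le\Lambda^2\sqrt{\omega\lambda}.$$
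By (5), these triples contribute at most $3m\Lambda^2\sqrt{\omega\lambda}$, except with probability $e^{-m}$. The same argument, with $u$ and $v$ interchanged and $\omega,\Lambda,\lambda$ unchanged, applies to the triples with a given second entry. Let $\mathcal E$ be the event that all these bounds hold. Then $\mathbb P(\mathcal E^c)\le2ve^{-m}$.

*Conclusion.* Let $\Gamma(a,b,y)$ consist of the triples $(a',b',y')$ with $\{a',b'\}\cap\{a,b\}\ne\varnothing$. Condition (i) of Lemma 6 follows from (4), and (ii) holds with $\kappa=12m\Lambda^2\sqrt{\omega\lambda}$. So, except with probability $(2v+2)e^{-m}$,
$$J(u,v)\le9\Lambda^3\lambda^2\omega^{1/3}+36m^2\Lambda^2\sqrt{\omega\lambda}\le m^2w(v)^{1/20}.$$
The last step uses $1/15-3\delta>1/20$ and $1/10-2\delta>1/20$. ∎

## 5. Proof of Theorem 4

Fix $v$ and put
$$\rho=w(v),\quad\lambda=\lambda_v,\quad m=\lceil20\lambda\rceil,\quad\Lambda=\rho^{-\delta},\quad\theta=\rho^{2\delta},\quad\eta=\rho^{5\delta}.$$
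Let $\mathcal E_v$ be the event that
$$J(x,z)\le m^2w(z)^{1/20}\quad\text{for all }x<z\le v.$$
By Lemma 7 and (2), $\mathbb P(\mathcal E_v^c)\le4v^3\rho^{20}\le\rho^{10}$.

For $z\le v$ define
$$N(z)=\{z\}\cup\{x<z:s_z(x)\ge\theta\}.$$
By (2),
$$w(N(z))\le2\lambda/\theta. \tag{7}$$
By (6), on $\mathcal E_v$ we have
$$J^\varnothing(x,z)\le m^2w(z)^{1/20}+\rho^\delta\qquad\text{if }x<z\le v\text{ and }x\notin N(z). \tag{8}$$

### Part (a)

By (3), it suffices to show that $v$ is bad with probability at most $\rho^2$. Let
$$X=\sum_{y\text{ threatens }v}q_y.$$
Since $p(v)\le\rho e^{2X}$ and $r(v)=\rho e^{\delta\lambda}$, the point $v$ can be bad only if $X>\delta\lambda/2$.

We bound $X$ on $\mathcal E_v$ in four steps. Each exceptional probability below bounds the probability that $\mathcal E_v$ holds and the stated estimate fails.

Consider only lines $L\ni v$ with $L_{<v}\ne\varnothing$. Let $L'$ be $L_{<v}$ with its first point removed. Every point of $L$ that threatens $v$ belongs to $L'$. Call $L$ *heavy* if $w(L_{<v})\ge\eta$, and *light* otherwise.

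**Step 1: a single line.** *For each $L\ni v$, except with probability $2e^{-m}$,*
$$\sum_{u\in L'}q_u\le6w(L_{<v})+\eta. \tag{9}$$

We first discard the influence of $L$ on its own points. For $u\in L'$ put
$$Z_u=\min\{p^L(u),r(u)\},\qquad\mu_u=w(u),\qquad\Gamma(u)=\{u\}.$$
By (W3), $w(u)\le\rho^{1/5}$ on $L'$. So condition (ii) of Lemma 6 holds with $\kappa=\Lambda\rho^{1/5}$.

For pairs in $L'$ we have $J^L=J$. On $\mathcal E_v$, the sum of $J^L$ over the pairs among any $m$ or fewer points of $L'$ is therefore at most $m^4\rho^{1/100}\le1/3$. Lemma 5 with $A=L$ gives (i). By Lemma 6, except with probability $2e^{-m}$,
$$T:=\sum_{u\in L'}Z_u\le3w(L_{<v})+\eta/2\le1/2.$$

Now restore the influence of $L$. List $L'$ as $u_1<u_2<\cdots$, and put $g_i=\prod_{j\le i}(1-q_{u_j})$, with $g_0=1$. The only points of $L$ that can act on $u_i$ are $u_1,\dots,u_{i-1}$. Hence $p(u_i)\le p^L(u_i)/g_{i-1}$. Since $q_{u_i}\le\min\{p(u_i),r(u_i)\}$,
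$$g_{i-1}-g_i=g_{i-1}q_{u_i}\le Z_{u_i}.$$
It follows that $g_i\ge1-T\ge1/2$ for every $i$. Therefore $q_{u_i}\le2Z_{u_i}$, which proves (9).

**Step 2: the first points of heavy lines.** *Let $F$ be the set of first points of the heavy lines. Except with probability $2e^{-m}$,*
$$\sum_{x\in F}s_v(x)q_x\le4\varepsilon\lambda. \tag{10}$$

By (W2), $\sum_{x\in F}s_v(x)^2\le\lambda$. Split $F$ into $F_0=\{x\in F:w(x)>\lambda^{-100}\}$ and $F_1=F\setminus F_0$.

For $x\in F_0$ we have $q_x\le\lambda^{1/10}w(x)$. Applying (1) at the last point of $F_0$, if there is one, gives $\sum_{x\in F_0}w(x)^2\le1+\log\lambda$. By Cauchy–Schwarz,
$$\sum_{x\in F_0}s_v(x)q_x\le\lambda^{3/5}\sqrt{1+\log\lambda}\le\varepsilon\lambda/2.$$

On $F_1$ apply Lemma 6 with $Z_x=s_v(x)q_x$, $\mu_x=s_v(x)w(x)$, $\mu=\varepsilon\lambda$, and
$$\Gamma(z)=\{z\}\cup\{x\in F_1:x<z,\ s_z(x)>\lambda^{-3}w(x)^\delta\}.$$
If $x<z$ are unrelated, then (6) gives $J^\varnothing(x,z)\le m^2\lambda^{-5}+\lambda^{-3}$ on $\mathcal E_v$. The sum over at most $m^2$ pairs is $O(1/\lambda)$, hence at most $1/3$. Since $q_x\le p(x)$, Lemma 5 gives (i).

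For $x\in\Gamma(z)\setminus\{z\}$ we have
$$r(x)^2\le\lambda^3w(x)^{2-3\delta}s_z(x)\le\lambda^{-96}w(x)s_z(x).$$
By (1) at $z$, it follows that $\sum_{x\in\Gamma(z)}r(x)^2\le2\lambda^{-95}$. Cauchy–Schwarz now gives (ii) with $\kappa=\lambda^{-2}$.

So $F_1$ contributes at most $3(\varepsilon\lambda+m\lambda^{-2})$, except with probability $2e^{-m}$. This proves (10).

**Step 3: the contribution of heavy lines.** Let $H=\{x<v:s_v(x)\ge\eta\}$. By (5) and (W1), except with probability $e^{-m}$,
$$\sum_{x\in H}s_v(x)\xi_x\le2\sum_{x\in H}s_v(x)q_x+m\varepsilon. \tag{11}$$

Suppose that (9) holds for every line and that (10) and (11) hold. For a heavy line, (9) gives $\sum_{u\in L'}q_u\le7w(L_{<v})$. Together with (10) and (W2), this yields $\sum_{x\in H}s_v(x)q_x\le11\varepsilon\lambda$.

A heavy line contributes to $X$ only if $L_{<v}$ contains a selected point, and it then contributes at most $7w(L_{<v})$. Since $m\le21\lambda$, the total contribution of heavy lines is at most
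$$7\sum_{x\in H}s_v(x)\xi_x\le7(22+21)\varepsilon\lambda=301\varepsilon\lambda.$$

**Step 4: the contribution of light lines.** Let $\mathcal A$ be the set of pairs $(x,u)$ such that $x<u<v$ lie on a light line. Put
$$Z_{(x,u)}=\xi_xq_u,\qquad\mu_{(x,u)}=w(x)w(u).$$
Light lines contribute at most $\sum Z_\alpha$ to $X$, and $\sum\mu_\alpha\le\varepsilon\lambda$ by (W2).

For $z<v$, let $\mathcal A_z$ be the set of pairs in $\mathcal A$ having a member in $N(z)$. Put $\Gamma(x,u)=\mathcal A_x\cup\mathcal A_u$.

To check (i), take at most $m$ pairwise unrelated pairs. They are disjoint, and all their points have weight less than $\eta$. Any two points $z'<z$ of their union satisfy $z'\notin N(z)$. For points in different pairs, this is because the pairs are unrelated. For points in the same pair, it holds because $s_z(z')\le s_v(z')<\eta<\theta$.

By (8), on $\mathcal E_v$ the sum of $J^\varnothing$ over all pairs of these points is at most
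$$2m^2(m^2\eta^{1/20}+\rho^\delta)\le1/3.$$
Since $\xi_xq_u\le\xi_xp(u)$, Lemma 5 gives (i) for $\mathcal E_v$, and hence for every subevent of $\mathcal E_v$.

To check (ii), fix $z<v$ and put $b_x=\sum_{u:(x,u)\in\mathcal A_z}r(u)\le\Lambda\eta$. Then $\sum_{\alpha\in\mathcal A_z}Z_\alpha\le\sum_xb_x\xi_x$. By (7),
$$\sum_xb_xq_x\le\Lambda^2\sum_{(x,u)\in\mathcal A_z}w(x)w(u)\le\Lambda^2\eta\,w(N(z))\le2\lambda\rho^\delta.$$
By (5) and a union bound, except with probability $ve^{-m}$, every $z<v$ satisfies
$$\sum_{\alpha\in\mathcal A_z}Z_\alpha\le4\lambda\rho^\delta+m\rho^{4\delta}\le5\lambda\rho^\delta.$$

Apply Lemma 6 to the intersection of this event with $\mathcal E_v$, taking $\kappa=10\lambda\rho^\delta$. Except with probability $(v+2)e^{-m}$, light lines contribute at most $3(\varepsilon\lambda+m\kappa)\le4\varepsilon\lambda$.

**Conclusion.** There are fewer than $v$ lines under consideration. Combining the four steps gives $X\le305\varepsilon\lambda<\delta\lambda/2$, except with probability at most
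$$\rho^{10}+(3v+5)e^{-m}\le\rho^2.$$
This proves (a).

### Part (b)

Let $u<v$ be points of $U$. If $u\notin N(v)$, then (8) gives $J^\varnothing(u,v)\le2\rho^\delta$ on $\mathcal E_v$. By Lemma 5,
$$\mathbb P(u,v\in I)\le e^{4\rho^\delta}\rho^2+\rho^{10}\le(1+6\rho^\delta)\rho^2.$$
For the remaining pairs, (4) and (7) give
$$\sum_{u\in N(v)\setminus\{v\}}\mathbb P(u,v\in I)\le\Lambda^2\rho\,w(N(v))\le2\lambda\rho^{1-4\delta}.$$
Hence
$$\mathbb E|I\cap U|^2\le(1+6\rho^\delta)w(U)^2+(1+4\lambda\rho^{-4\delta})w(U).$$
By (a), $(\mathbb E|I\cap U|)^2\ge(1-2\rho)w(U)^2$. Since $w(U)\ge\rho^{-1/2}$,
$$\operatorname{Var}|I\cap U|\le(8\rho^\delta+5\lambda\rho^{1/2-4\delta})w(U)^2\le\rho^{\delta/2}w(U)^2.$$
This completes the proof of Theorem 4. ∎

## 6. Proof of Theorem 2

In this section, $\lesssim$ hides constants depending only on $K$. Put
$$Q_j=\{x_1,\dots,x_{4^j}\},\qquad P_k=Q_k\setminus Q_{k-1}.$$
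For a Euclidean line $L$, write $n_j=n_j(L)=|L\cap Q_j|$. Since $n_j\le K2^j$, the Szemerédi–Trotter theorem gives, for all $s>0$,
$$\#\{L:n_j(L)\ge\max(2,s)\}\lesssim16^j/s^3. \tag{12}$$
For $v\in P_k$ and $L\ni v$, define
$$W(L,v)=\sum_{j=1}^k2^{-j}\,|(L\cap Q_j)\setminus\{v\}|.$$

**Lemma 8.** *There are $C$ and $k_0$, depending only on $K$, such that for each $k\ge k_0$ at least $4^{k-1}$ points $v\in P_k$ satisfy:*

* **(G1)** *$W(L,v)\le C$ for every line $L\ni v$;*
* **(G2)** *$\sum_{L\ni v}W(L,v)^2\le Ck$;*
* **(G3)** *$v$ lies on no line through two points of $Q_{\lfloor k/5\rfloor}$.*

*Proof.* Since $|P_k|=\frac34\cdot4^k$, it suffices to show that each condition fails for at most $4^k/8$ points.

*(G3).* This fails for at most $16^{k/5}K2^k=K2^{9k/5}$ points, which is small enough for large $k$.

*(G1).* Let $h$ be a large integer. Call $L$ *rich* if, for some $i$ with $h\le i<k$,
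$$n_{k-i}(L)\ge\max(2,\,2^{k-i-i/6}).$$
By (12), each $i$ accounts for $\lesssim2^{k-i/2}$ lines. So rich lines cover $\lesssim4^k2^{-h/2}$ points of $Q_k$. Choose $h=h(K)$ so that they cover at most $4^k/8$.

Every line that is not rich satisfies
$$\sum_{j=1}^k2^{-j}n_j\le Kh+\sum_{j\ge1}2^{-j}+\sum_{i\ge0}2^{-i/6}\lesssim1.$$
Thus (G1) holds for every point on no rich line.

*(G2).* By Markov's inequality, it suffices to prove
$$\sum_{v\in P_k}\sum_{L\ni v}W(L,v)^2\lesssim k4^k. \tag{13}$$
Expand the square as a sum over pairs of points of $L\setminus\{v\}$. Separating equal and distinct points shows that the left side is at most
$$2\sum_{1\le i\le j\le k}2^{-i-j}\Big(4^{i+k}+\sum_{L:\,n_j\ge2}n_in_jn_k\Big).$$
The terms $4^{i+k}$ contribute $\lesssim k4^k$. We split the other terms according to $n_i$.

*Lines with $n_i\ge2$.* Dyadic summation in (12) gives $\sum_{L:\,n_j\ge2}n_j^3\lesssim k16^j$ for every $j\le k$. By Hölder's inequality,
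$$2^{-i-j}\sum_{L:\,n_i\ge2}n_in_jn_k\lesssim k\,2^{(i+j+4k)/3}.$$
The sum over $i\le j\le k$ is $\lesssim k4^k$.

*Lines with $n_i=1$ and $n_j\ge2$.* Let $s>0$. For a fixed $x\in Q_i$, the sum of $n_j$ over the lines through $x$ with $n_j\ge2$ is at most $2\cdot4^j$. So the lines with $n_k\le s$ contribute at most $2s4^{i+j}$ to $\sum n_jn_k$.

By (12), among all lines with $n_j\ge2$, the $a$-th largest value of $n_j$ is $\lesssim(16^j/a)^{1/3}$. Hence any $M$ of these lines have $\sum n_j\lesssim16^{j/3}M^{2/3}$. The number of our lines with $t<n_k\le2t$ is $\lesssim16^k/t^3$, so they contribute $\lesssim2^{(4j+8k)/3}/t$ to $\sum n_jn_k$.

Sum over $t=s,2s,4s,\dots$ and choose $s=2^{(4k-j)/3-i}$. This gives
$$2^{-i-j}\sum_{L:\,n_i=1,\ n_j\ge2}n_jn_k\lesssim2^{-i-j}\Big(s4^{i+j}+\frac{2^{(4j+8k)/3}}s\Big)\lesssim2^{(2j+4k)/3}.$$
The sum over $i\le j\le k$ is again $\lesssim k4^k$. This proves (13). ∎

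*Proof of Theorem 2.* Let $G_k\subseteq P_k$ be the set of points satisfying (G1)–(G3). Order $V=\bigcup_{k\ge k_0}G_k$ as in the given sequence. It is a linear space whose lines are its intersections, of size at least two, with Euclidean lines.

Give each point of $G_k$ the weight $\rho_k=c2^{-k}$, where $c=c(K)\in(0,w_0]$ is small. For $v\in G_k$ we have $w(L_{<v})\le cW(L,v)$ and $\lambda_v\ge k\log2$. So (G1) and (G2) imply (W1) and (W2) when $c$ is small enough.

Suppose $x<u<v$ are collinear, with $u\in G_j$ and $v\in G_k$. Then $x,u\in Q_j$, so $j>k/5$ by (G3). Hence $w(u)\le c2^{-k/5}\le w(v)^{1/5}$, which is (W3).

These conditions remain true if we increase $k_0$. Since $w(G_k)\ge c2^{k-2}$, we may choose $k_0=k_0(K)$ so that
$$w(G_k)\ge\rho_k^{-1/2}\ \text{ for all }k\ge k_0,\qquad\sum_{k\ge k_0}16\rho_k^{\delta/2}<1.$$
Let $I$ be given by Theorem 4. We have $\mathbb E|I\cap G_k|\ge\frac34w(G_k)$, so Chebyshev's inequality gives
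$$\mathbb P\big(|I\cap G_k|<w(G_k)/2\big)\le16\rho_k^{\delta/2}.$$
Thus some outcome satisfies $|I\cap G_k|\ge c2^{k-3}$ for **all** $k\ge k_0$. For each $n\ge4^{k_0}$, this outcome contains at least $c\sqrt n/16$ of the first $n$ points.

To cover small $n$, add the point $x_1\notin V$. On each line through $x_1$ that contains two points of $I$, delete the later one. The resulting set is in general position and retains at least half of $I$ in every initial segment. The theorem holds with $c_K=\min(c/32,2^{-k_0})$. ∎

## 7. Proof of Theorem 3

All constants in this section are absolute. Fix $\ell\ge2$. For real $t\ge2$, call a finite set $P\subset\mathbb R^2$ *$t$-small* if it has at most $\min(t,\ell)$ points on any line and
$$|P|\log\ell\le t^2\log t.$$

**Lemma 9.** *There is $t_0$ such that, for $t\ge t_0$, every $t$-small set becomes $(t/2)$-small after removing $O(t)$ suitable subsets in general position.*

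*Proof.* Let $P$ be $t$-small. Dyadic summation in the Szemerédi–Trotter theorem, as in [13], shows that any $s$ points of $P$ span
$$O(s^2\log\ell+st^2)=O(st^2\log t)$$
collinear triples.

Repeatedly remove a point lying in the fewest collinear triples of the current set, and order $P$ in reverse order of removal. Then each point is the last point of $O(t^2\log t)$ collinear triples. Hence, for every $v\in P$,
$$\sum_{L\ni v}|L_{<v}|^2\le|P|+2\sum_{L\ni v}\binom{|L_{<v}|}2=O(t^2\log t).$$
For a small absolute constant $c\in(0,w_0]$, the constant weight $w=c/t$ therefore satisfies (W1) and (W2). Condition (W3) is automatic. Theorem 4 gives a random set in general position that contains each point with probability at least $c/(2t)$.

Take $M=\lceil8t/c\rceil$ independent samples, and let $P'$ be the set of points in none of them. Each point lies in $P'$ with probability at most $e^{-4}<1/32$. So $|P'|\le|P|/8$ with probability at least $3/4$.

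For any line $L$ we have $\mathbb E|L\cap P'|\le t/32$. Each sample has at most two points on $L$, so changing one sample changes $|L\cap P'|$ by at most $2$. By McDiarmid's inequality,
$$\mathbb P(|L\cap P'|>t/2)\le\exp\big(-t^2/(32M)\big)=e^{-\Omega(t)}.$$
For large $t$, the set $P$ spans at most $|P|^2\le t^5$ lines. So some outcome has $|P'|\le|P|/8$ and at most $t/2$ points of $P'$ on every line. Since $\frac18t^2\log t\le(t/2)^2\log(t/2)$ for $t\ge4$, this $P'$ is $(t/2)$-small. ∎

*Proof of Theorem 3.* Put $t=\ell+2\sqrt{n\log\ell/\log n}$. Then $t\ge n^{1/4}$, so $t^2\log t\ge n\log\ell$, and the given set is $t$-small.

Apply Lemma 9 with $t,t/2,t/4,\dots$ until the parameter is below $t_0$. This uses $O(t)$ sets in general position and leaves $O(1)$ points, which we take as singletons. Assigning each point to one set that contains it gives the required partition. ∎
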